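\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2cm]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem*{thm*}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{construction}[thm]{Construction}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\cE}{\mathcal E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cS}{\mathcal S}
\newcommand{\cO}{\mathcal O}
\newcommand{\fS}{\mathfrak S}
\newcommand{\LL}{\mathbb L}
\newcommand{\Z}{\mathbb Z}
\newcommand{\sH}{\mathsf H}
\newcommand{\RG}{R\Gamma}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\Hdg}{\mathrm H}
\newcommand{\HT}{\mathrm{HT}}
\newcommand{\et}{\text{\rm\'et}}
\newcommand{\op}{\mathrm{op}}
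\newcommand{\pt}{\mathrm{pt}}
\DeclareMathOperator{\Tup}{Tup}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\CAlg}{CAlg}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\QCoh}{QCoh}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\GL}{GL}

\title{Integral Hodge decomposition for stacks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the theorems of Deligne--Illusie, Fontaine--Messing and Kato hold for quotient stacks in all cohomological degrees, although the Hodge weights of such stacks are unbounded. Let $[U/G]$ be Hodge-proper, with $U$ and $G$ smooth of dimension at most $d$. Over a smooth $\Z[1/d!]$-algebra the Hodge filtration on its de Rham cohomology splits. Over the Witt vectors of a finite field of characteristic $p>d+1$, the $p$-adic \'etale cohomology of its Raynaud generic fiber has the same rank and the same torsion as its Hodge cohomology. After shrinking the base, both statements hold for every Hodge-proper stack with quasi-affine diagonal. In contrast, we exhibit a smooth proper stack for which degeneration fails at every prime.
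\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Integral Hodge theory for schemes}
Let $k$ be a perfect field of characteristic $p$, let $W=W(k)$, and let $X$ be a smooth proper $W$-scheme of relative dimension $d$. The Hodge, de Rham and $p$-adic \'etale cohomology groups of $X$ always have the same rank. If $p$ is large compared to $d$, they also have the same torsion.

\begin{thm}[\cite{FM,Kato,Fal}]\label{classical}
If $d<p$, then $H^n_\dR(X/W)\simeq\bigoplus_{i+j=n}H^i(X,\Omega^j_{X/W})$ as filtered modules. If $d<p-1$, this module is also isomorphic to $H^n_\et(X_{\overline\eta},\Z_p)\otimes_{\Z_p}W$, where $X_{\overline\eta}$ is the geometric generic fiber.
\end{thm}

The counterpart of the first statement modulo $p$ is the theorem of Deligne and Illusie \cite{DI}. The bound on $d$ appears because the crystalline Frobenius is divisible by $p^i$ on the $i$-th step of the Hodge filtration only for $i<p$. For arbitrary $d$ the same methods therefore treat only the cohomology in degrees below $p$. Some restriction is necessary: Petrov \cite{Pet23} constructed $X$ with $d=p+1$ whose special fiber has a non-degenerate Hodge-to-de Rham spectral sequence.

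\subsection{Generalization to stacks}
Following Kubrak and Prikhodko \cite{KP22}, call a smooth quasi-compact quasi-separated Artin stack $\X$ over a Noetherian ring $R$ \emph{Hodge-proper} if all the modules
$$H^n_\Hdg(\X/R)=\bigoplus_{i+j=n}H^i(\X,\wedge^j\LL_{\X/R})$$
are finitely generated. They proved the Deligne--Illusie theorem for such stacks in degrees below $p$. Letting $p$ grow with the degree, they deduced degeneration in characteristic zero for stacks with a Hodge-proper integral model.

For a fixed prime this covers only finitely many degrees. As soon as $\X$ has a stabilizer of positive dimension, $\wedge^j\LL_\X$ is nonzero for every $j$, so no prime is large compared to all the Hodge weights. Our main results show that Theorem~\ref{classical} holds nevertheless. The relevant bound is the dimension of a presentation of $\X$.

In the next two statements $U$ is a smooth algebraic space and $G$ is a smooth group scheme acting on it. Both are finitely presented and of relative dimension at most $d$, where $d\ge1$. The group need not be reductive, connected or affine.

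\begin{thm*}[\ref{thm:A}]
Let $R$ be a smooth $\Z[1/d!]$-algebra, or let $R=W(k)$ with $p>d$. If $\X=[U/G]$ is Hodge-proper over $R$, then there is an equivalence of filtered complexes
$$\RG_\dR(\X/R)\simeq\bigoplus_{j\ge0}\RG(\X,\wedge^j\LL_{\X/R})[-j].$$
In particular the Hodge-to-de Rham spectral sequence degenerates in all degrees over every $R$-algebra.
\end{thm*}

\begin{thm*}[\ref{thm:B}]
Let $k$ be finite of characteristic $p>d+1$, and let $\X=[U/G]$ be Hodge-proper over $W$. Then for every $n\ge0$ there are non-canonical isomorphisms
$$H^n_\et(\widehat\X_{\mathbb C_p},\Z_p)\otimes_{\Z_p}W\simeq H^n_\dR(\X/W)\simeq H^n_\Hdg(\X/W),$$
where $\widehat\X_{\mathbb C_p}$ is the Raynaud generic fiber.
\end{thm*}

In particular, the inequality $\dim H^n_\et(\widehat\X_{\mathbb C_p},\mathbb F_p)\le\dim H^n_\dR(\X_k/k)$ of \cite{KP24}, which underlies Totaro's conjecture, is an equality for all $n$ in this range. Some bound on $p$ is needed here too, since the inequality is strict for $B\mathrm{Spin}_{11}$ at $p=2$ \cite{Tot}. For a reductive group acting on a smooth proper scheme we obtain an integral Hodge decomposition of equivariant singular cohomology (Corollary~\ref{cor:equivariant}).

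If one does not ask for an explicit bound, a quotient presentation is unnecessary.

\begin{thm*}[\ref{thm:C}]
Let $R$ be a domain smooth over $\Z$, and let $\X$ be a Hodge-proper $1$-Artin stack over $R$ whose generic fiber has quasi-affine diagonal. There is a nonzero $s\in R$ such that the first theorem holds for $\X$ over $R[1/s]$, and the second holds after any base change $R[1/s]\to W(k)$ with $k$ finite.
\end{thm*}

The hypothesis on the diagonal cannot simply be dropped. The classifying stack of a non-isotrivial abelian scheme over a projective curve is smooth and proper, and degeneration fails for it modulo every prime (Proposition~\ref{prop:counter}). We also prove two results that need no properness. These are the existence of divided Frobenii in all weights (Theorem~\ref{thm:frob}) and a decomposition of the whole de Rham complex in characteristic $p$ (Theorem~\ref{thm:DI}).

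\paragraph{Strategy.}
The cohomology of $[U/G]$ is computed from the spaces $G^n\times U$, whose dimensions are unbounded. However, every structure map of the bar construction is a product of maps $Y_1\times\dots\times Y_m\to Y$ whose \emph{target} has dimension at most $d$. No diagonal $Y\to Y\times Y$ occurs. Pullback along such a map starts from a complex with weights in $[0,d]$, so it sees only these weights in its target. Hence a multiplicative structure that exists naturally in weights $\le d$ extends, by the K\"unneth formula, to all weights on the whole bar construction. Applied to divided Frobenii, this gives the first theorem.

For the second theorem we must show that Breuil--Kisin cohomology modulo $p$ has no $u$-torsion. The usual argument bounds this torsion by the height of Frobenius, which is now unbounded. Instead, we use the same principle to construct a filtration opposite to the conjugate one, in which $u$ has weight $w<p-1$. It shows that the $u$-Bockstein differential of order $r$ lowers weights by at most $rw$. The Nygaard filtration shows that the first nonzero differential lowers them by at least $r(p-1)$. So there is no such differential.

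\subsection{Relation to previous work and further directions}
Degeneration for stacks in degrees below $p$ is \cite[Theorem 1.3.23]{KP22}; tame stacks were treated earlier by Satriano \cite{Sat}. Prismatic cohomology of Hodge-proper stacks, its \'etale comparison and rational degeneration are developed in \cite{KP24}, which we use in Section~\ref{sec:etale}. Results of Drinfeld and Bhatt--Lurie \cite{BL} (see also \cite{AS}) decompose any $p$ consecutive steps of the conjugate filtration, but do not control the extensions between weights that differ by $p$.

In all degrees, degeneration in characteristic $p$ is known for $BG$ with $G$ reductive. It is due to Totaro \cite{Tot} at non-torsion primes, where he also compares with singular cohomology, and to Petrov \cite{Pet25} at all primes. Petrov's argument, and its extension by Ishizuka and Yoshikawa \cite{IY}, rest on splittings of Frobenius or weaker variants of them. We assume no such splitting. On the other hand, our bound does not recover Petrov's theorem at small primes.

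Several ingredients are borrowed. The truncated divided Frobenii and the length count in Section~\ref{sec:linear} follow \cite{FL,FM,Kato,Fal}. The structure of Breuil--Kisin cohomology of schemes in low degrees is due to Min \cite{Min} and Li--Liu \cite{LL} (see also \cite{Car,Li}), and the comparison of torsion exponents under Frobenius goes back to this work. Section~\ref{sec:qa} combines standard tools from \cite{RG,EHKV,GNPP}. What is new is the passage to unbounded weights, together with the opposite filtration of Section~\ref{sec:opposite}.

We do not treat ramified bases. We also leave open the borderline cases $d=p$ of the first theorem and $d=p-1$ of the second, and whether affine stabilizers suffice in the third.

\subsection{Plan of the paper}
Section~\ref{sec:pres} proves the lifting principle and constructs the presentations to which it applies. Section~\ref{sec:deg} treats de Rham cohomology and contains the counterexample. Section~\ref{sec:etale} treats prismatic and \'etale cohomology.

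\paragraph{Notations and conventions.}
\begin{enumerate}
\item Categories of complexes are $\infty$-categories. For a complex $M$ we write $M/x=\cone(x\colon M\to M)$. By $\Coh^+(R)$ we denote the bounded below complexes with finitely generated cohomology modules. Base rings are regular Noetherian of finite Krull dimension. Stacks are quasi-compact and quasi-separated.
\item A \emph{filtered complex} is a diagram $M^0\leftarrow M^1\leftarrow\cdots$, with transition maps $\iota$. We put $M^i=M^0$ for $i<0$. Filtered and graded complexes carry the Day convolution.
\item Cohomology theories are defined on smooth affine schemes and right Kan extended to smooth stacks. We write $\sH_j(\X)=\RG(\X,\wedge^j\LL_{\X/R})[-j]$, and $F^\bullet(\X)$ for $\RG_\dR(\X/R)$ with its Hodge filtration. By \cite{KP22}, this filtration is complete, $\gr^jF(\X)=\sH_j(\X)$, and $F^j(\X)$ lies in degrees $\ge j$. These complexes satisfy smooth descent and commute with base change of finite Tor-amplitude, hence with any change of our base rings.
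\end{enumerate}

\section{Presentations}\label{sec:pres}

\subsection{The lifting principle}
Let $\cE$ be a symmetric monoidal $\infty$-category. Let $\Tup(\cE)$ be the opposite of the symmetric monoidal envelope of $\cE^\op$ \cite[\S2.2.4]{HA}. Its objects are finite tuples of objects of $\cE$, which we call \emph{entries}, and
\begin{equation}\label{eq:tup}
\Map\big((x_a)_{a\in A},(y_b)_{b\in B}\big)=\coprod_{\alpha\colon B\to A}\ \prod_{a\in A}\Map\Big(x_a,\bigotimes_{\alpha(b)=a}y_b\Big).
\end{equation}
There is a functor $\otimes\colon\Tup(\cE)\to\cE$, natural with respect to symmetric monoidal functors.

\begin{defn}
Let $\rho\colon\cE\to\cE'$ be a symmetric monoidal functor. An object $x\in\cE$ is \emph{$\rho$-small} if $\Map(x,y)\to\Map(\rho x,\rho y)$ is an equivalence for every $y\in\cE$.
\end{defn}

Small objects need not be closed under tensor products. This does not matter for the following statement.

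\begin{lem}\label{lem:lift}
Let $D$ be a diagram in $\Tup(\cE')$ each of whose entries is equivalent to the image of a $\rho$-small object. Then $D$ lifts to $\Tup(\cE)$.
\end{lem}
\begin{proof}
By \eqref{eq:tup}, the functor $\Tup(\rho)$ is fully faithful on tuples of $\rho$-small objects. The diagram $D$ lands in the essential image of these tuples.
\end{proof}

\begin{construction}\label{constr:EQ}
Let $\cS$ be a category with finite products, and let $\cC$ be a symmetric monoidal $\infty$-category. A functor $Q\colon\cS^\op\to\CAlg(\cC)$ is the same as a lax symmetric monoidal functor $\cS^\op\to\cC$ \cite[Theorem 2.4.3.18]{HA}. We say that $Q$ is \emph{K\"unneth} if this functor is symmetric monoidal.

Let $\cE_Q$ be the category of triples $(Y,M,\mu)$, where $Y\in\cS^\op$, $M\in\cC$ and $\mu\colon M\to Q(Y)$. It is the lax equalizer of a symmetric monoidal and a lax symmetric monoidal functor $\cS^\op\times\cC\to\cC$. By \cite[Construction IV.2.1]{NS} it is symmetric monoidal, compatibly with the projection to $\cS^\op\times\cC$. The space of maps from $(Y,M,\mu)$ to $(Y',M',\mu')$ is the equalizer of
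\begin{equation}\label{eq:leq}
\Hom_\cS(Y',Y)\times\Map(M,M')\rightrightarrows\Map(M,Q(Y')).
\end{equation}
\end{construction}

\begin{prop}\label{prop:section}
Let $\theta\colon Q\to T$ be a map of functors $\cS^\op\to\CAlg(\cC)$, with $T$ K\"unneth. Let $D\colon I\to\Tup(\cS^\op)$ be a diagram, and let $X_\nu$ be the product of the entries of $D(\nu)$. Assume that
$$\Map(T(Y),Q(Z))\longrightarrow\Map(T(Y),T(Z))$$
is an equivalence for every entry $Y$ of $D$ and every $Z\in\cS$. Then $D$ lifts to a diagram in $\Tup(\cE_Q)$ with entries $(Y,T(Y),\mu)$, where $\theta\mu\simeq\mathrm{id}$. This lift induces a section of the map of $I$-diagrams $\theta\colon Q(X_\bullet)\to T(X_\bullet)$ in $\cC$.
\end{prop}
\begin{proof}
The map $\theta$ induces a symmetric monoidal functor $\rho\colon\cE_Q\to\cE_T$. Since $T$ is K\"unneth, $Y\mapsto(Y,T(Y),\mathrm{id})$ is a symmetric monoidal functor $\cS^\op\to\cE_T$. It carries $D$ to a diagram in $\Tup(\cE_T)$.

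For an entry $Y$, the assumption with $Z=Y$ gives a section $\mu$ of $\theta_Y$. By the assumption and \eqref{eq:leq}, the object $(Y,T(Y),\mu)$ is $\rho$-small. So Lemma~\ref{lem:lift} gives the lift. Applying $\otimes$, we get a diagram in $\cE_Q$ lying over $\nu\mapsto(X_\nu,T(X_\nu),\mathrm{id})$. This is the required section.
\end{proof}

\begin{rem}
The section need not be a map of algebras. It is natural only for morphisms of tuples, and the diagonal $Y\to Y\times Y$ does not define a morphism between the tuples $(Y,Y)$ and $(Y)$.
\end{rem}

\subsection{Presentations of bounded size}
From now on $\cS$ is the category of smooth finitely presented algebraic spaces over the base ring $R$, unless stated otherwise.

\begin{defn}
A \emph{presentation of size $\le d$} of a smooth Artin stack $\X$ consists of a finite poset $\Pi$, a diagram $D\colon\Pi\times\Delta\to\Tup(\cS^\op)$ whose entries have relative dimension at most $d$, and compatible maps $X_\nu\to\X$ from the products of the entries. We require that
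$$\sH_j(\X)\simeq\lim_\nu\sH_j(X_\nu)\qquad\text{for all }j.$$
\end{defn}

Since the Hodge filtration is complete, it follows that $F^\bullet(\X)\simeq\lim_\nu F^\bullet(X_\nu)$. In any bounded range of degrees these limits are computed by finite limits. Hence presentations are stable under base change.

\begin{ex}\label{ex:bar}
Let $G$ be a group in $\cS$ acting on $U\in\cS$. Send $[n]\in\Delta$ to the tuple
$$(\pt,\underbrace{G,\dots,G}_n,U).$$
The $i$-th face merges the entries numbered $i$ and $i+1$, using $\pt\times G\to\pt$, the multiplication or the action. A degeneracy inserts an entry $G$, using the unit as a map from the empty product. These are morphisms of tuples and satisfy the simplicial identities. The construction is functorial in the pair $(G,U)$.

The products $G^\bullet\times U$ form the \v Cech nerve of $U\to[U/G]$. So $[U/G]$ has a presentation of size $\le\max(\dim U,\dim G)$.
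\end{ex}

\begin{ex}
Let $G$ be commutative. To a finite pointed set attach the tuple indexed by it, with $\pt$ at the base point and $G$ elsewhere. Addition makes this functorial in pointed maps. Evaluating on the simplicial $n$-sphere, we get a presentation of the higher stack $K(G,n)$ of size $\le\dim G$.
\end{ex}

\subsection{Stacks with quasi-affine diagonal}\label{sec:qa}
Call a $1$-Artin stack a \emph{global quotient} if it carries a $\GL_r$-torsor whose total space is an algebraic space. This property passes to stacks representable over it. We need the following form of Chow's lemma.

\begin{lem}\label{lem:chow}
Let $\mathcal Z$ be an integral stack of finite type over a field of characteristic zero, with quasi-affine diagonal. There is a composition of blow-ups $\mathcal Z'\to\mathcal Z$ which is birational and whose source is a smooth global quotient.
\end{lem}
\begin{proof}
Choose an atlas $v\colon V\to\mathcal Z$ with $V$ affine. The map $v$ is quasi-affine, and the (underived) sheaf $v_*\cO_V$ is the union of its coherent subsheaves. Hence for some coherent $\mathcal F\subset v_*\cO_V$ the map $V\to\mathbb V(\mathcal F)=\Spec_{\mathcal Z}\Sym\mathcal F$ is a monomorphism.

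Let $r$ be the generic rank of $\mathcal F$, and let $f\colon\mathcal Z_1\to\mathcal Z$ be the blow-up of its $r$-th Fitting ideal. The quotient $\mathcal V$ of $f^*\mathcal F$ by its torsion is a vector bundle \cite[I.5.4]{RG}. The scheme $V_1=V\times_{\mathcal Z}\mathcal Z_1$ is flat over $\mathcal Z_1$, so the monomorphism $V_1\to\mathbb V(f^*\mathcal F)$ factors through $\mathbb V(\mathcal V)$.

The stabilizer of a geometric point $z$ of $\mathcal Z_1$ acts freely on the nonempty fiber of $V_1$ over $z$. Therefore it acts faithfully on $\mathcal V_z$. So the frame bundle of $\mathcal V$ is an algebraic space \cite[Lemma 2.12]{EHKV}. Finally, apply to $\mathcal Z_1$ a resolution of singularities that is functorial for smooth maps \cite[Theorem 3.36]{Kol}.
\end{proof}

\begin{prop}\label{prop:qa}
Let $R$ be a domain smooth over $\Z$, with fraction field $K$. Let $\X$ be a smooth $1$-Artin stack over $R$ such that $\X_K$ has quasi-affine diagonal. Then, for some nonzero $s\in R$ and some $d$, the stack $\X_{R[1/s]}$ has a presentation of size $\le d$.
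\end{prop}
\begin{proof}
We first construct a cubical hyperresolution of $\X_K$, following \cite[I.2]{GNPP} or \cite[\S5.2]{PS}. Recall the procedure. To resolve a finite diagram, one takes the irreducible components of its terms and their images in the other terms. One resolves these in order, each time dominating the modifications already chosen. One then repeats the process with the diagram formed by the discriminant and its preimage, which has smaller dimension.

This uses only closed images, closures of graphs and resolutions of integral objects. So it applies to stacks proper and schematic over $\X_K$, whose dimensions are bounded below. These stacks have quasi-affine diagonal, so every resolution can be chosen as in Lemma~\ref{lem:chow}. We obtain a finite poset $\Pi$ and a diagram of proper schematic maps $\epsilon_\alpha\colon\X_\alpha\to\X_K$, with $\X_\alpha\to\X_\beta$ for $\alpha\ge\beta$, in which every $\X_\alpha$ is a smooth global quotient.

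Fix an atlas $v\colon V\to\X$ with $V$ affine. The pullbacks $V_\alpha$ form a cubical hyperresolution of $V_K$. The Du Bois complex of a smooth variety is its de Rham complex \cite[\S7.3]{PS}, so
\begin{equation}\label{eq:db}
\Omega^j_V\longrightarrow\lim_\alpha R\epsilon_{\alpha*}\Omega^j_{V_\alpha}
\end{equation}
is an equivalence over $K$. Spread out the diagram and the torsors. The cones of \eqref{eq:db} are coherent and vanish for large $j$, so they all vanish after inverting some $s$.

Let $C_j$ be the cone of $\wedge^j\LL_\X\to\lim_\alpha R\epsilon_{\alpha*}\wedge^j\LL_{\X_\alpha}$. The cone of \eqref{eq:db} has a finite filtration with graded pieces $v^*C_a\otimes\Omega^{j-a}_{V/\X}$ for $0\le a\le j$. By induction $C_j=0$ for all $j$. Thus $\sH_j(\X)\simeq\lim_\alpha\sH_j(\X_\alpha)$.

Let $Z_\beta\to\X_\beta$ be a $\GL_{r_\beta}$-torsor which is an algebraic space. Put $G_\alpha=\prod_{\beta\le\alpha}\GL_{r_\beta}$, and let $U_\alpha$ be the product over $\X_\alpha$ of the pullbacks of the $Z_\beta$ with $\beta\le\alpha$. Then $U_\alpha$ is a smooth algebraic space, $\X_\alpha=[U_\alpha/G_\alpha]$, and the pair $(G_\alpha,U_\alpha)$ is functorial in $\alpha$. Example~\ref{ex:bar} gives the presentation.
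\end{proof}

\section{Degeneration of the Hodge-to-de Rham spectral sequence}\label{sec:deg}
In Sections~\ref{sec:frob} and~\ref{sec:linear} the base ring is $A=W(k)[[t_1,\dots,t_m]]$, with $k$ perfect. It carries the Frobenius lift $\sigma$ with $\sigma(t_i)=t_i^p$, which is finite free. Objects of the derived category are implicitly $p$-completed. For a filtered complex $M$ put
$$\widetilde M=\cone\Big(\iota-p\colon\bigoplus_{i\ge1}M^i\to\bigoplus_{i\ge0}M^i\Big),\qquad\text{so that}\qquad\widetilde M/p\simeq\bigoplus_{i\ge0}\gr^iM/p.$$

\subsection{Divided Frobenii in all weights}\label{sec:frob}
\begin{construction}
Let $B$ be a smooth $A$-algebra. Let $S=A[x_b:b\in B]$, and let $J$ be the kernel of the surjection $\theta\colon S\to B$, $x_b\mapsto b$. Let $D$ be the divided power envelope of $J$. The rings $D$ and $D/J^{[r]}$ are flat over $A$. Indeed, $S$ is a filtered union of finitely generated polynomial algebras surjecting onto $B$, and in each of them the kernel is locally generated by part of a system of \'etale coordinates.

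Filter the differential graded algebra $\Omega_D^\bullet=D\otimes_S\Omega^\bullet_{S/A}$ by $F^i\Omega^n_D=J^{[i-n]}\Omega^n_D$. By the filtered Poincar\'e lemma \cite[Theorem 7.2]{BO}, the map $\theta\colon F^i\Omega_D^\bullet\to\Omega^{\ge i}_{B/A}$ is a quasi-isomorphism modulo $p$.

Extend $\sigma$ to $S$ by $\varphi(x_b)=x_b^p$. For $x\in J$ we have $\varphi(x)\in x^p+pS\subset pD$. So $\varphi$ extends to $\Omega_D^\bullet$, where it represents the crystalline Frobenius. Put
$$Q^i(B)=\{\omega\in F^i\Omega_D^\bullet:\ \varphi(\omega)\in p^i\Omega_D^\bullet\}.$$
This is a filtered commutative differential graded algebra, strictly functorial in $B$. Thus $\theta\colon Q^\bullet\to F^\bullet$ is a map of functors with values in filtered $E_\infty$-algebras.
\end{construction}

Write $\Fil_i(B)=\tau^{\le i}(\Omega^\bullet_{B/A}/p)$ for the conjugate filtration. The inverse Cartier map $C^{-1}$ identifies $\sigma^*\Omega^i_{B/A}[-i]/p$ with its graded piece $\gr_i(B)$.

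\begin{lem}\label{lem:Q}
\begin{enumerate}
\item The map $\theta\colon Q^i\to F^i$ is an equivalence for $i\le p-1$.
\item The maps $\varphi_i=\theta\circ p^{-i}\varphi$ on $Q^i$ assemble into a natural map $\widetilde Q\to\sigma_*F^0$.
\item Modulo $p$, its restriction to $\gr^iQ/p$ factors naturally through $\sigma_*\Fil_i$. The composite to $\sigma_*\gr_i$ is $C^{-1}\circ\gr^i\theta$.
\end{enumerate}
\end{lem}
\begin{proof}
Since $v_p(p^r/r!)\ge\min(r,p-1)$, we have $\varphi(J^{[r]})\subset p^{\min(r,p-1)}D$. Also $\varphi$ is divisible by $p^n$ on $n$-forms. Hence $Q^i=F^i\Omega_D^\bullet$ for $i\le p-1$, which gives (1). Part (2) follows from $\varphi_i\iota=p\varphi_{i+1}$.

For (3), the same divisibilities show that $Q^i$ contains all forms of degree $\ge i$, and that its part of degree $i-1$ is $J^{[1]}\Omega_D^{i-1}$. So the complex $\gr^iQ$ vanishes in degrees $>i$ and equals $B\otimes_S\Omega^i_{S/A}$ in degree $i$. The map of complexes $\varphi_i\colon\gr^iQ\to\Omega^\bullet_{B/A}/p$ therefore lands in $\tau^{\le i}$. In degree $i$ it is given by
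$$b_0\,dx_{b_1}\wedge\dots\wedge dx_{b_i}\longmapsto b_0^p\,(b_1\cdots b_i)^{p-1}\,db_1\wedge\dots\wedge db_i.$$
The class of the right hand side is $C^{-1}(b_0\,db_1\wedge\dots\wedge db_i)$.
\end{proof}

\begin{thm}\label{thm:frob}
Let $\X$ be a smooth Artin stack over $A$ with a presentation of size $\le p-1$. Then the crystalline Frobenius extends to an equivalence
$$\Phi\colon\sigma^*\widetilde{F(\X)}\xrightarrow{\ \sim\ }F^0(\X).$$
\end{thm}
\begin{proof}
The functor $F^\bullet$ is K\"unneth, by the K\"unneth formula for quasi-coherent cohomology. If $Y$ is an entry of the presentation, then $F^i(Y)=0$ for $i\ge p$. So $F^\bullet(Y)$ is left Kan extended from the degrees $0,\dots,p-1$, and maps out of it depend only on these degrees of the target. By Lemma~\ref{lem:Q}(1), Proposition~\ref{prop:section} applies. It gives a section $s$ of $Q^\bullet(X_\bullet)\to F^\bullet(X_\bullet)$. Let $\Phi$ be the linearization of
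$$\widetilde{F(\X)}\longrightarrow\lim_\nu\widetilde{F(X_\nu)}\xrightarrow{\ s\ }\lim_\nu\widetilde{Q(X_\nu)}\longrightarrow\lim_\nu\sigma_*F^0(X_\nu)=\sigma_*F^0(\X).$$

It suffices to check that $\Phi$ is an equivalence modulo $p$. The complexes $\lim_\nu\Fil_i(X_\nu)$ filter $F^0(\X)/p$, with graded pieces $\sigma^*\sH_i(\X)/p$. This filtration is exhaustive, since the quotient by its $i$-th step lies in degrees $>i$. The source of $\Phi/p$ is $\bigoplus_i\sigma^*\sH_i(\X)/p$. By Lemma~\ref{lem:Q}(3) and $\theta s\simeq\mathrm{id}$, the $i$-th summand maps to the $i$-th step and splits its projection to the $i$-th graded piece. Hence $\Phi/p$ is an equivalence.
\end{proof}

\subsection{Filtered complexes with divided Frobenii}\label{sec:linear}
By convention $M/p^\infty=M$. Call a complex over $A$ \emph{elementary} if it is a direct sum of shifts of modules $A/p^e$ with $1\le e\le\infty$. For finite $e$ we have $R\Hom(A/p^e,M)=(M/p^e)[-1]$. So a map to an elementary complex has a section as soon as it is surjective on $H^*(-/p^e)$ for all $e\le\infty$.

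\begin{prop}\label{prop:linear}
Let $M$ be a filtered complex such that $M^i\in\Coh^+(A)$ lies in degrees $\ge i$. Assume that $\sigma^*\widetilde M\simeq M^0$. Then every $\gr^iM$ is elementary, and $M^i\to\gr^iM$ has a section.
\end{prop}
\begin{proof}
For $e,r\ge1$ put $A_{e,r}=A/(p^e,t_1^r,\dots,t_m^r)$. For $L\in\Coh^+(A)$ let $h^n_{e,r}(L)$ be the length of $H^n(L\otimes A_{e,r})$. The module $A_{e,pr}=\sigma^*A_{e,r}$ is an iterated extension of $p^m$ copies of $A_{e,r}$. Therefore
\begin{equation}\label{eq:length}
h^n_{e,pr}(L)\le p^mh^n_{e,r}(L)=h^n_{e,pr}(\sigma^*L).
\end{equation}
If equality holds, then $H^n(L\otimes A_{e,pr})\to H^n(L\otimes A_{e,r})$ is surjective.

\smallskip\noindent\emph{Step 1: degeneration over $A_{e,r}$.} Let $a_n$ be the length of the kernel of
$$\iota-p\colon\bigoplus_{i\ge1}H^n(M^i\otimes A_{e,r})\longrightarrow\bigoplus_{i\ge0}H^n(M^i\otimes A_{e,r}).$$
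Both sums are finite, so the cokernel has length $h^n_{e,r}(M^0)+a_n$. Hence $h^n_{e,r}(\widetilde M)=h^n_{e,r}(M^0)+a_n+a_{n+1}$. The hypothesis and \eqref{eq:length} give
$$p^m\big(h^n_{e,r}(M^0)+a_n+a_{n+1}\big)=h^n_{e,pr}(M^0)\le p^mh^n_{e,r}(M^0).$$
So all $a_n$ vanish, and \eqref{eq:length} is an equality for $M^0$.

If some $\iota\colon H^n(M^{i+1}\otimes A_{e,r})\to H^n(M^i\otimes A_{e,r})$ had a nonzero kernel, this kernel would contain a nonzero element killed by $p$. This contradicts $a_n=0$. So all these maps are injective, and $h^n_{e,r}(M^0)=\sum_ih^n_{e,r}(\gr^iM)$. It follows that \eqref{eq:length} is an equality for each $\gr^iM$.

\smallskip\noindent\emph{Step 2: passage to the limit.} Put $L=\gr^iM$ and $L_0=L\otimes_AW$. Let $r$ tend to infinity along powers of $p$, with $e$ fixed or also tending to infinity. Inverse limits are exact on modules of finite length. So Step~1 shows that the maps $M^i\to L$ and $L\to L_0$ are surjective on $H^*(-/p^e)$ for all $e\le\infty$.

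The complex $L_0$ is elementary over the discrete valuation ring $W$, so $L\to L_0$ has a $W$-linear section. The induced map $L_0\otimes_WA\to L$ is an equivalence modulo $(t_1,\dots,t_m)$, hence an equivalence by Nakayama's lemma. Thus $L$ is elementary, and $M^i\to L$ has a section.
\end{proof}

\begin{rem}
Let $m=0$, and let $\X$ be Hodge-proper and as in Theorem~\ref{thm:frob}. The vanishing of the $a_n$ shows that every $H^n_\dR(\X_{W_e}/W_e)$ is a strongly divisible filtered module in the sense of Fontaine and Laffaille \cite{FL}, with no bound on its weights in terms of $p$.
\end{rem}

\subsection{Integral degeneration}
\begin{thm}\label{thm:A}
Let $R$ be a smooth $\Z[1/d!]$-algebra, or let $R=W(k)$ with $k$ perfect of characteristic $p>d$. Let $\X$ be a Hodge-proper stack over $R$ with a presentation of size $\le d$. Then there is an equivalence of filtered complexes
$$F^i\RG_\dR(\X/R)\simeq\bigoplus_{j\ge i}\sH_j(\X).$$
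For every $R$-algebra $R'$ the Hodge-to-de Rham spectral sequence of $\X_{R'}$ degenerates at the first page.
\end{thm}
\begin{proof}
The completion of $R$ at a maximal ideal is a ring $A$ as above, with $p>d$. The complexes $F^i(\X_A)=F^i(\X)\otimes_RA$ lie in $\Coh^+(A)$, so they are already $p$-complete. Theorem~\ref{thm:frob} and Proposition~\ref{prop:linear} apply to them.

In particular each module $H=H^n(\sH_j(\X))$ has projective dimension at most $1$, since this can be checked on completions. Hence $\sH_j(\X)$ is the direct sum of the perfect complexes $H[-n]$. The obstruction to lifting $H[-n]\to\sH_j(\X)$ to $F^j(\X)$ lies in $\Hom_R(H[-n],F^{j+1}(\X)[1])$. The formation of this module commutes with flat base change. The obstruction vanishes over every completion, so it is zero.

The resulting sections give compatible maps $\bigoplus_{j\ge i}\sH_j(\X)\to F^i(\X)$. They are equivalences because $F^j(\X)$ lies in degrees $\ge j$. The last assertion follows by base change.
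\end{proof}

\subsection{Decomposition in positive characteristic}
Let $\Y$ be a smooth stack over a perfect field $k$ of characteristic $p$, with relative Frobenius $\phi$. Choose a smooth hypercover $v_\bullet\colon V_\bullet\to\Y$ by affine schemes. The complex $\phi_*\Omega^\bullet_\Y\in\QCoh(\Y^{(1)})$ is the totalization of $v^{(1)}_{\bullet*}\phi_*\Omega^\bullet_{V_\bullet}$. Truncating termwise gives it an exhaustive multiplicative filtration $\Fil_\bullet$. By the Cartier isomorphism and descent for the cotangent complex \cite{KP22}, the graded pieces are $\wedge^i\LL[-i]$, where $\LL=\LL_{\Y^{(1)}/k}$.

\begin{thm}\label{thm:DI}
Assume that $\Y$ has a smooth lift to $W_2(k)$, and that $\LL$ is represented by a complex $\mathcal V^0\to\mathcal V^1$ of vector bundles of ranks less than $p$. Then
$$\phi_*\Omega_\Y^\bullet\simeq\bigoplus_{i\ge0}\wedge^i\LL[-i]\qquad\text{in }\QCoh(\Y^{(1)}).$$
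If $\Y$ is Hodge-proper, its Hodge-to-de Rham spectral sequence degenerates in all degrees.
\end{thm}

This applies to $[U/G]$ with $\dim U,\dim G<p$, whenever the stack lifts. The pair $(G,U)$ need not lift.

\begin{proof}
We first split $\Fil_1$, as in \cite{DI}. For a smooth $W_2(k)$-algebra $B$, define $S,J,\theta,\varphi$ as in Section~\ref{sec:frob}. The complex $[J/J^2\to B\otimes_S\Omega^1_S]\otimes k$ is a functorial resolution of $\Omega^1_{B\otimes k}[-1]$. The formulas $x\mapsto\theta\varphi(x)/p$ and $dx_b\mapsto b^{p-1}db$ define a Frobenius-linear map from it to $\tau^{\le1}\Omega^\bullet_{B\otimes k}$, which induces $C^{-1}$. Taking $V_\bullet$ to be the reduction of a hypercover of the lift, we obtain a section $\LL[-1]\to\Fil_1$.

For a perfect complex $\mathcal V$ put $Q_i(\mathcal V)=(\mathcal V[-1])^{\otimes i}_{h\Sigma_i}$ and $T_i(\mathcal V)=\wedge^i\mathcal V[-i]$. These polynomial functors preserve finite totalizations, and the product map $Q_i\to T_i$ extends from vector bundles to perfect complexes \cite[\S3]{BM}. Multiplication in $\phi_*\Omega^\bullet_\Y$ gives a map $Q_i(\LL)\to\Fil_i$. Since the Cartier isomorphism on $V_\bullet$ is multiplicative, this map lifts $Q_i(\LL)\to T_i(\LL)$. It therefore suffices to find a section of the latter.

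We apply Proposition~\ref{prop:section}. Take $\cS^\op$ to be the category of vector bundles on $\Y^{(1)}$, and $\cC$ the graded objects of $\QCoh(\Y^{(1)})$. The functor $T$ is K\"unneth, and $Q_i\to T_i$ is an equivalence for $i<p$. The vector group $\mathbb V(\mathcal V^1)$ acts on $\mathbb V(\mathcal V^0)$ by translations. The corresponding bar diagram has entries $0,\mathcal V^0,\mathcal V^1$, on which $T_i$ vanishes for $i\ge p$. So $Q_i\to T_i$ has a section on the cosimplicial bundle $\mathcal V^0\oplus(\mathcal V^1)^{\oplus\bullet}$, whose normalization is $\mathcal V^0\to\mathcal V^1$. Totalizing gives the required section.

The last assertion follows by comparing dimensions.
\end{proof}

\subsection{A counterexample}
Let $R$ be a ring of $S$-integers in a number field. Let $C$ be a smooth projective curve over $R$ with geometrically connected fibers. Let $\mathcal A\to C$ be an abelian scheme whose Hodge bundle $\omega=\mathrm{Lie}(\mathcal A/C)^\vee$ has positive degree. For example, one can take the universal abelian surface over a compact Shimura curve with sufficient level structure.

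The stack $\X=B_C\mathcal A$ is smooth and proper over $R$, hence Hodge-proper \cite{KP22}. Its bar construction involves fiber products over $C$, so it is not a diagram of tuples.

\begin{prop}\label{prop:counter}
For every finite residue field $k$ of $R$, the Hodge-to-de Rham spectral sequence of $\X_k$ does not degenerate at the first page.
\end{prop}
\begin{proof}
We work over $k$. Let $\pi\colon\X\to C$ be the projection, and let $\mathcal V$ be the first higher direct image of $\cO_{\mathcal A}$ on $C$. The direct images of $\cO$ on the \v Cech nerve of $C\to\X$ form the cosimplicial sheaves $\wedge^q(\mathcal V^{\oplus\bullet})$. Each has cohomology $\Sym^q\mathcal V$, in degree $q$. So $R\pi_*\cO_\X$ has cohomology only in even degrees.

Since $\wedge^a\LL_{\X/C}=\pi^*\Sym^a\omega[-a]$, the relative Hodge cohomology is also even, and the relative spectral sequence degenerates. Let $\mathcal H^*$ be the relative de Rham cohomology, with its Gauss--Manin connection $\nabla$. Then $\nabla$ is a derivation, and $\bigoplus_aF^a\mathcal H^{2a}=\Sym^*\omega$ is a subalgebra of $\mathcal H^*$.

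Let $\omega_e\subset\Sym^{p^e}\omega$ be the $e$-th Frobenius pullback of $\omega$. By Riemann--Roch, $h^0(\omega_e)$ tends to infinity. Choose $e\ge1$ with $h^0(\omega_e)>h^0(\omega_{e-1})$, and put $a=p^e$. The bundle $\omega_e$ is locally spanned by $p$-th powers, which $\nabla$ kills. So $\nabla$ preserves $\omega_e$ and restricts to its canonical connection. By Cartier descent there is $s\in H^0(C,\omega_e)$ with
$$0\ne\nabla s\in H^0(C,F^a\mathcal H^{2a}\otimes\Omega^1_C).$$

The obstruction to lifting $s\in H^a(\X,\wedge^a\LL_{\X/C})$ to $H^a(\X,\wedge^a\LL_{\X/k})$ lies in
$$H^{a+1}(\X,\wedge^{a-1}\LL_{\X/C}\otimes\pi^*\Omega^1_C)=H^0(C,\gr^{a-1}_F\mathcal H^{2a}\otimes\Omega_C^1).$$
The equality holds because $R^1\pi_*\cO_\X=0$ and $C$ is a curve. The obstruction is the class of $\nabla s$ modulo $F^a$, which is zero. If the spectral sequence degenerated, a lift of $s$ would come from $H^{2a}(F^a\RG_\dR(\X/k))$. Then $s$ would be the image of an absolute de Rham class, hence horizontal. This is a contradiction.
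\end{proof}

\section{Comparison with \'etale cohomology}\label{sec:etale}
In this section $k$ is a finite field of odd characteristic $p$, and the base ring is $W=W(k)$. Let $\fS=W[[u]]$, with $\varphi(u)=u^p$ and $E=u-p$, so that $\fS/E=W$. Complexes are implicitly $(p,E)$-completed. We trivialize Breuil--Kisin twists using $E$.

\subsection{Prismatic cohomology}\label{sec:prism}
For $w\ge1$ let $\fS_w$ be the ring $\fS$ with the filtration $\fS_w^i=E^{\lceil i/w\rceil}\fS$. Thus $E$ has weight $w$. For a filtered $\fS_w$-module $K$, put $\overline K=K\otimes_{\fS_w}W$, where $W$ has the trivial filtration. Explicitly,
$$\overline K{}^i=\cone(E\colon K^{i-w}\to K^i).$$
For a complex $M$ over $\fS$ we write $E^\bullet M=M\otimes_\fS\fS_1$.

Let $\RG_\fS$ be prismatic cohomology relative to $(\fS,(E))$, and put $\RG_\HT=\RG_\fS/E$. We use the following facts, all functorial in a smooth $W$-algebra $B$.
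\begin{enumerate}
\item[(P1)] The complex $\RG_\HT(B)$ is an $E_\infty$-algebra over $B$. Its conjugate filtration $\Fil_j=\tau^{\le j}$ has graded algebra $\bigoplus_j\Omega_B^j[-j]$ \cite[Theorem 1.8]{BS}.
\item[(P2)] There is an equivalence $\Fil_1\simeq\LL_{B/\fS}[-1]$ \cite[Proposition 4.15]{BS}. So the map $\LL_{B/W}\to\LL_{B/\fS}$ induced by $W\to\fS$ gives a $B$-linear section $\Omega^1_B[-1]\to\Fil_1$.
\item[(P3)] The Nygaard filtration is an $\fS_1$-module $N$ with $N^0=\varphi^*\RG_\fS(B)$ and $\overline N=F^\bullet(B)$. Frobenius is a map of $\fS_1$-modules $N\to E^\bullet\RG_\fS(B)$, and it identifies $\gr^iN$ with $\Fil_i$ \cite[\S\S5.1--5.2]{BL}.
\end{enumerate}

By (P1), $\RG_\fS$ is K\"unneth on $\cS$. For the same reason $\RG_\fS(\X)\simeq\lim_\nu\RG_\fS(X_\nu)$ for any presentation of $\X$. If $\X$ is Hodge-proper, then by \cite{KP24} we have $\RG_\fS(\X)\in\Coh^+(\fS)$, the groups $H^n_\et(\widehat\X_{\mathbb C_p},\Z_p)$ are finitely generated, and
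\begin{equation}\label{eq:etale}
\RG_\et(\widehat\X_{\mathbb C_p},\Z_p)\otimes_{\Z_p}W(\mathbb C_p^\flat)\simeq\RG_\fS(\X)\otimes_\fS W(\mathbb C_p^\flat).
\end{equation}

\subsection{The opposite filtration}\label{sec:opposite}
Let $\cE$ be the category of filtered $\fS_w$-modules. Let $\cE'$ be the category of triples $(M,L,\alpha)$, where $M$ is a complex over $\fS$, $L$ is a filtered complex over $W$, and $\alpha\colon L^0\simeq M/E$. The functor $\rho\colon\cE\to\cE'$ given by $K\mapsto(K^0,\overline K)$ is symmetric monoidal.

\begin{lem}\label{lem:small}
If $L^i=0$ for $i>w$, then $(M,L,\alpha)$ is the image of a $\rho$-small object.
\end{lem}
\begin{proof}
The functor $\rho$ has a right adjoint $\rho'$, given by $\rho'(M,L,\alpha)^i=M\times_{L^0}L^i$. For $0\le i\le w$ we have $K^{i-w}=K^0$. So $K^i\to\overline K{}^i$ and $K^0\to\overline K{}^0$ have the same fiber. That is, the unit $K\to\rho'\rho K$ is an equivalence in degrees $\le w$.

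Let $\cE_{\le w}\subset\cE$ be generated under colimits and shifts by the free modules on one generator of filtration degree at most $w$. Maps out of an object of $\cE_{\le w}$ do not detect modules that vanish in degrees $\le w$. Hence every $K\in\cE_{\le w}$ is $\rho$-small. Moreover $\overline K{}^i=0$ for $i>w$, because this holds for the generators.

Let $K\to\rho'(M,L,\alpha)$ be the coreflection into $\cE_{\le w}$. It is an equivalence in degrees $\le w$. Thus $K^0=M$, and for $i\le w$
$$\overline K{}^i=\cone(E\colon M\to M\times_{L^0}L^i)=L^i.$$
For $i>w$ both $\overline K{}^i$ and $L^i$ vanish. So $\rho K\to(M,L,\alpha)$ is an equivalence.
\end{proof}

\begin{prop}\label{prop:opposite}
Let $\X$ be a smooth stack over $W$ with a presentation of size $\le w$, where $1\le w\le p-1$. Then there are a splitting $\RG_\HT(\X)\simeq\bigoplus_j\sH_j(\X)$ of the conjugate filtration and a filtered $\fS_w$-module $P$ such that
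$$P^0=\RG_\fS(\X),\qquad\overline P{}^i=\bigoplus_{j\ge i}\sH_j(\X)\subset\RG_\HT(\X).$$
\end{prop}
\begin{proof}
For a smooth $W$-algebra $B$, let $Q(B)$ be the free graded $E_\infty$-algebra over $B$ on $\Omega^1_B[-1]$, placed in weight $1$. By (P1) and (P2) there are natural maps of graded $E_\infty$-algebras
$$Q\longrightarrow(\Fil_j)_j\longrightarrow(\sH_j)_j.$$
The composite is an equivalence in weights $<p$, and its target is K\"unneth. By Proposition~\ref{prop:section} the presentation lifts to a diagram in $\Tup(\cE_Q)$.

To an object $(Y,H,\mu)$ of $\cE_Q$ attach the triple
$$M=\RG_\fS(Y),\qquad L^i=\bigoplus_{j\ge i}H_j,\qquad\alpha\colon\bigoplus_jH_j\xrightarrow{\ \mu\ }\bigoplus_jQ_j(Y)\longrightarrow\RG_\HT(Y).$$
Here $M$ and $L$ are symmetric monoidal functors, and $\alpha$ is a symmetric monoidal transformation. On the entries of our diagram $\alpha$ splits the conjugate filtration, so it is an equivalence on them and on their tensor products. We obtain a diagram in $\Tup(\cE')$ whose entries satisfy $L^i=0$ for $i>w$.

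By Lemmas~\ref{lem:small} and~\ref{lem:lift} this diagram lifts to $\Tup(\cE)$. Apply $\otimes$, and let $P$ be the limit of the resulting diagram in $\cE$. The direct sums over $j$ commute with this limit because $\sH_j$ lies in degrees $\ge j$.
\end{proof}

\subsection{Bockstein differentials}
Fix $w$ with $1\le w<p-1$. We collect the structures obtained so far.

\begin{defn}\label{def:adm}
An \emph{admissible system} consists of the following data.
\begin{enumerate}
\item A complex $M\in\Coh^+(\fS)$ with a decomposition $M/E\simeq\bigoplus_{j\ge0}H_j$.
\item An $\fS_w$-module $P$ with $P^0=M$, such that $\overline P{}^i\to M/E$ identifies $\overline P{}^i$ with $\bigoplus_{j\ge i}H_j$.
\item An $\fS_1$-module $N$ with $N^0\simeq\varphi^*M$, such that every map $\overline N{}^{i+1}\to\overline N{}^i$ is split injective.
\item A map of $\fS_1$-modules $N\to E^\bullet M$ which identifies $\gr^iN$ with $\bigoplus_{j\le i}H_j\subset M/E$.
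\end{enumerate}
\end{defn}

\begin{prop}\label{prop:bock}
In an admissible system the modules $H^n(M/p)$ are free over $k[[u]]$. Moreover, the maps $P^i\to P^0$ and $N^i\to N^0$ are injective on $H^*(-/p)$.
\end{prop}
\begin{proof}
In this proof we reduce all complexes modulo $p$ without changing notation, so that $E=u$. Put $V_j=H^*(H_j)$ and $V=\bigoplus_jV_j=H^*(M/u)$.

For $C\in\Coh^+(k[[u]])$, let $r(C)$ be the least $r\ge1$ such that $k[[u]]/u^r$ is a direct summand of some $H^n(C)$. Put $r(C)=\infty$ if there is none. Consider the triangles
\begin{equation}\label{eq:tri}
C/u\xrightarrow{\ u^s\ }C/u^{s+1}\longrightarrow C/u^s.
\end{equation}
Since $C$ is a sum of shifts of cyclic modules, the boundary map of \eqref{eq:tri} on cohomology vanishes for $s<r(C)$. For $s=r(C)<\infty$ it factors through a nonzero map $\beta\colon H^*(C/u)\to H^{*+1}(C/u)$.

\smallskip\noindent\emph{Step 1: strictness.} Let $(K,v)$ be $(P,w)$ or $(N,1)$, and put $K^i_s=\cone(u^s\colon K^{i-sv}\to K^i)$. The triangle
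\begin{equation}\label{eq:triK}
K_1^{i-sv}\longrightarrow K^i_{s+1}\longrightarrow K^i_s
\end{equation}
maps to \eqref{eq:tri} with $C=K^0$. By (2) and (3) of Definition~\ref{def:adm}, the map on the first terms is injective on cohomology. So the boundary map of \eqref{eq:triK} vanishes for $s<r(K^0)$. By induction on $s$,
\begin{equation}\label{eq:inj}
H^*(K^i_s)\longrightarrow H^*(K^0/u^s)\quad\text{is injective for all $i$ and all finite }s\le r(K^0).
\end{equation}

Suppose now that $r=r(M)$ is finite. Let $\beta\colon V\to V$ be the corresponding nonzero map, and take $x\in V_i$.

\smallskip\noindent\emph{Step 2: $\beta x\in V_{\ge i-rw}$.} By Step~1, the class $x\in H^*(P^i_1)$ lifts to $H^*(P^i_r)$. The boundary of this lift in \eqref{eq:triK} lies in $H^*(P_1^{i-rw})=V_{\ge i-rw}$, and it equals $\beta x$.

\smallskip\noindent\emph{Step 3: $\beta x\in V_{\le i-r(p-1)}$.} By (4), the triangle
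$$\gr^{i+s}N\longrightarrow N^i/N^{i+s+1}\longrightarrow N^i/N^{i+s}$$
maps to \eqref{eq:tri} with $C=M$, injectively on the cohomology of the first terms. Hence $x\in H^*(\gr^iN)$ lifts to $H^*(N^i/N^{i+r})$. The boundary of this lift is $\beta x\in H^*(\gr^{i+r}N)=V_{\le i+r}$.

Since $N^0\simeq\varphi^*M$, we have $r(N^0)=pr$. By \eqref{eq:inj}, all transition maps of the filtered complex $L^\bullet=N^\bullet_{pr}$ are injective on cohomology. So the boundary map $H^*(L^i/L^{i+r})\to H^{*+1}(\gr^{i+r}L)$ is zero. By naturality for $N\to L$, the class $\beta x$ dies in the cohomology of
$$\gr^{i+r}L=\cone\big(u^{pr}\colon\gr^{i+r-pr}N\to\gr^{i+r}N\big).$$
By (4), the map $u^{pr}$ here induces the inclusion $V_{\le i+r-pr}\subset V_{\le i+r}$. This proves the claim.

\smallskip Since $w<p-1$, Steps~2 and~3 give $\beta x=0$. So $\beta=0$, a contradiction. Thus $r(M)=\infty$, which is the first assertion. Then \eqref{eq:inj} holds for all $s$. We have $K^i=\lim_sK^i_s$, because $K^{i-sv}=K^0$ for large $s$ and $K^0$ is $u$-complete. The second assertion follows by passing to the limit.
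\end{proof}

To treat higher $p$-torsion we use the d\'ecalage functor $L\eta_p$ \cite[\S6]{BMS}. It commutes with direct sums, restriction of scalars and flat base change, and $H^n(L\eta_pC)\simeq pH^n(C)$. The reduction $L\eta_pC/p$ is the complex $H^*(C/p)$ with its Bockstein differential \cite[Proposition 6.12]{BMS}.

Consequently $L\eta_p$ preserves the cone of any map $f$ that is injective on $H^*(-/p)$. Indeed, the natural map $\cone(L\eta_pf)\to L\eta_p\cone(f)$ is then an equivalence both modulo $p$ and after inverting $p$.

\begin{prop}\label{prop:structure}
In an admissible system every $H^n(M)$ is a direct sum of modules $\fS/p^e$ with $1\le e\le\infty$, and $M\simeq(M/E)\otimes_W\fS$.
\end{prop}
\begin{proof}
Regard $P$ and $N$ as complexes of graded modules over the Rees algebras of $\fS_w$ and $\fS_1$, which are $p$-torsion free. Apply $L\eta_p$ to the whole system. By Proposition~\ref{prop:bock}, the maps
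$$E\colon M\to M,\qquad E\colon P^{i-w}\to P^i,\qquad E\colon N^{i-1}\to N^i,\qquad\iota\colon N^{i+1}\to N^i$$
are injective on $H^*(-/p)$. So $L\eta_p$ preserves their cones. The result is therefore again an admissible system, with summands $L\eta_pH_j$. By induction, $H^n((L\eta_p)^eM/p)$ is free over $k[[u]]$ for every $e\ge0$.

Put $H=H^n(M)$. The module $p^eH/p^{e+1}H$ embeds into $H^n((L\eta_p)^eM/p)$, so it is free. Choose a basis of $H/pH$ adapted to the kernels of the surjections $p^e\colon H/pH\to p^eH/p^{e+1}H$. A basis vector in the $e$-th kernel has a lift killed by $p^e$: if $p^ex=p^{e+1}y$, take $x-py$. Choose such a lift with $e$ minimal, and lift arbitrarily the basis vectors lying in no kernel. We get a map $\bigoplus_a\fS/p^{e_a}\to H$. It is bijective on the graded pieces of the $p$-adic filtration, hence bijective.

In particular $H$ has projective dimension at most $1$, so $M\simeq\bigoplus_nH^n(M)[-n]$. Since $E$ is a nonzerodivisor on $\fS/p^e$ with quotient $W/p^e$, the last assertion follows.
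\end{proof}

\subsection{Integral Hodge decomposition}
\begin{thm}\label{thm:B}
Let $\X$ be a Hodge-proper stack over $W$ with a presentation of size $\le p-2$. Then
$$\RG_\fS(\X)\simeq\bigoplus_{j\ge0}\sH_j(\X)\otimes_W\fS$$
as complexes of $\fS$-modules. For every $n\ge0$ there are isomorphisms
$$H^n_\et(\widehat\X_{\mathbb C_p},\Z_p)\otimes_{\Z_p}W\simeq H^n_\dR(\X/W)\simeq H^n_\Hdg(\X/W).$$
In particular $\dim_{\mathbb F_p}H^n_\et(\widehat\X_{\mathbb C_p},\mathbb F_p)=\dim_kH^n_\dR(\X_k/k)$.
\end{thm}
\begin{proof}
Take $w=p-2$ and $M=\RG_\fS(\X)$. Proposition~\ref{prop:opposite} gives parts (1) and (2) of Definition~\ref{def:adm}. The Nygaard filtration gives parts (3) and (4), by (P3) and because the Hodge filtration splits by Theorem~\ref{thm:A}. So the first assertion follows from Proposition~\ref{prop:structure}.

Hence \eqref{eq:etale} identifies the \'etale and the Hodge cohomology after extending scalars to the discrete valuation ring $W(\mathbb C_p^\flat)$. They therefore have the same rank and the same elementary divisors. The comparison with de Rham cohomology is Theorem~\ref{thm:A}. The last assertion follows by universal coefficients.
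\end{proof}

\begin{cor}[Equivariant Hodge decomposition]\label{cor:equivariant}
Let $X$ be a smooth proper $W$-scheme with an action of a group scheme $G$, which is an extension of a finite constant group $\Gamma$ by a reductive group $G^0$. Assume that $\dim X,\dim G\le p-2$, and fix an embedding $W\subset\mathbb C$. Then for every $n\ge0$
$$H^n_{G(\mathbb C)}(X(\mathbb C),\Z)\otimes_\Z W\simeq\bigoplus_{i+j=n}H^i([X/G],\wedge^j\LL_{[X/G]/W}).$$
\end{cor}
\begin{proof}
By \cite{KP24}, the stack $[X/G^0]$ is Hodge-proper, and its algebraic and Raynaud generic fibers have the same $p$-adic \'etale cohomology. Both properties pass to $[X/G]$ on taking homotopy $\Gamma$-invariants. It remains to combine Theorem~\ref{thm:B} with Artin's comparison between \'etale and singular cohomology.
\end{proof}

The order of $\Gamma$ may be divisible by $p$, so both sides can have torsion in infinitely many degrees.

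\begin{thm}\label{thm:C}
Let $R$ be a domain smooth over $\Z$, and let $\X$ be a Hodge-proper $1$-Artin stack over $R$ whose generic fiber has quasi-affine diagonal. Then there is a nonzero $s\in R$ with the following properties.
\begin{enumerate}
\item The Hodge filtration on $\RG_\dR(\X/R)[1/s]$ splits. In particular the Hodge-to-de Rham spectral sequence degenerates in all degrees over every $R[1/s]$-algebra.
\item For every finite field $k$ and every map $R[1/s]\to W(k)$, the conclusions of Theorem~\ref{thm:B} hold for $\X_{W(k)}$.
\end{enumerate}
\end{thm}
\begin{proof}
By Proposition~\ref{prop:qa}, $\X$ has a presentation of size $\le d$ over $R[1/s]$ for some $s$ and some $d\ge1$. Replace $s$ by $(d+1)!\,s$. Presentations and Hodge-properness are stable under base change, so Theorems~\ref{thm:A} and~\ref{thm:B} apply.
\end{proof}

\end{document}
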